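\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\boldsymbol 1}
\newcommand{\cA}{\mathcal A}

\title[The regularity threshold for inverse-power absorption]{Harmonic measure and the regularity threshold for inverse-power absorption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For \(\Delta u=\lambda u^{-p}\) in dimension \(n\ge2\), we identify the exponent at which weak solutions lose their regularity. Let \(d_n\) be the supremum of the Hausdorff dimensions of harmonic measures in \(\R^n\), and put \(p_n=(n-d_n)/(d_n-n+2)\). For \(0<p<p_n\), every weak solution is stationary and has the optimal regularity \(C^{1,(1-p)/(1+p)}\). No minimality, stability or continuity is assumed. For \(p>p_n\), every smooth strict subsolution is an \(L^1\) limit of bounded \(H^1\) weak solutions that are discontinuous almost everywhere. In the plane the answer is complete: all weak solutions are continuous if and only if \(p<1\). For \(n\ge3\) one has \(0.76<p_n<1\), and only the value \(p=p_n\) remains undecided. As a consequence, large-mass uniqueness for Maz'ya's one-pole problem holds among all weak solutions in the plane, and fails in higher dimensions when \(p_n<p<1\).
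\end{abstract}
\maketitle

\section{\bf Introduction}

Let \(\Omega\subset\R^n\) be open, \(n\ge2\). We study
\begin{equation}\label{eq:problem}
 \Delta u=\lambda u^{-p},\qquad u>0\ \text{ a.e. in }\Omega,\qquad \lambda>0,\quad p>0 .
\end{equation}
A \emph{weak solution} has \(u,u^{-p}\in L^1_{\rm loc}(\Omega)\) and satisfies the equation in distributions. It is subharmonic, hence locally bounded and in \(H^1_{\rm loc}\), and we always take its upper semicontinuous representative. Put \(\gamma=2/(1+p)\). For \(p<1\), \eqref{eq:problem} is the equation of the Alt--Phillips energy \cite{AP}. It is also the absorption case of Problem~50 in \cite{Mazya}, which asks for existence, uniqueness and regularity of solutions with one boundary pole. The values \(p=2\) and \(p=3\) model electrostatic membranes and thin films.

The available regularity results concern special classes of solutions. For \(p<1\), Phillips proves that minimizers are \(C^{1,\gamma-1}\) \cite{Phillips}, and D\'avila and Montenegro treat maximal solutions obtained by regularization \cite{DM}. Hu et al.\ \cite{HLTWZ} and Long, Tao and Zou \cite{LTZ} work with classical positive solutions in the plane. There a logarithmic gradient estimate yields the Morrey bound \(\int_{B_r}u^{-p}\lesssim r^\gamma\), and \(C^1\) regularity and stationarity pass to limits \cite[Lemmas~2.1 and~2.3, Section~3.2]{LTZ}. For \(p>1\), the zero set of a H\"older continuous stationary solution is described in \cite{DWW,WZ}. For general weak solutions, the results known to us bound the dimension of the zero set \cite{JL,DPP,DP}. They do not decide whether the solution is continuous.

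We show that this question is governed by harmonic measure. For a measure \(\omega\), let \(\dim\omega\) be the infimum of the Hausdorff dimensions of the Borel sets that carry it. Let \(d_n\) be the supremum of \(\dim\omega\) over the harmonic measures of all domains in \(\R^n\), so that \(n-d_n\) is Bourgain's constant \cite{BG}. Set
\begin{equation}\label{eq:threshold}
 \beta_n=d_n-n+2,\qquad p_n=\frac2{\beta_n}-1=\frac{n-d_n}{d_n-n+2}.
\end{equation}
Theorems~\ref{thm:regularity} and~\ref{thm:wild} give the dichotomy
\[
 \begin{array}{ll}
 0<p<p_n: &\text{every weak solution is }C^{1,\gamma-1}_{\rm loc}\text{ and stationary};\\[3pt]
 p>p_n\text{ or }p\ge1: &\text{some bounded }H^1\text{ weak solutions are discontinuous a.e.}
 \end{array}
\]
The first statement also covers solutions with dead cores and bounded measurable coefficients \(\lambda\ge0\). In the second range the irregular solutions are abundant: they approximate every smooth strict subsolution and share its boundary values. For example, on a smooth bounded domain the membrane problem \(\Delta u=\lambda u^{-2}\), \(u|_{\partial\Omega}=1\), has uncountably many of them at every \(\lambda\) below the pull-in value.

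The theorem of Jones and Wolff \cite{JW} gives \(d_2=1\), so \(p_2=1\) and every planar exponent is decided. For \(n\ge3\), Bourgain proved \(d_n<n\) \cite{Bourgain}, and Wolff's snowflakes give \(d_n>n-1\) \cite{Wolff,LVV}. Thus \(0<p_n<1\), and irregular solutions occur inside the Alt--Phillips range. The recent bounds \(d_n<n-1+e^{-2}\) and \(d_3<2.083\) of Badger and Jain \cite{BJ} give
\[
 0.76<\tanh1<p_n<1\quad(n\ge3),\qquad 0.84<p_3<1 .
\]
We do not decide the endpoint \(p=p_n\) when \(n\ge3\). The consequences for the one-pole problem are in Corollary~\ref{cor:one-pole}.

The regularity proof rests on Theorem~\ref{thm:uniform}. It turns the qualitative bound \(\dim\omega\le d_n\) into a power decay estimate that is uniform over all nonnegative subharmonic functions. The argument combines compactness with a selection of scales as in Pliss's lemma \cite{Pliss}. Limits of rescaled subharmonic functions are also used in \cite{BJ}, where they give a variational characterization of \(d_n\). From that paper we use only the two numerical bounds above.

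The irregular solutions come from the Baire category method for differential inclusions, in the form used in \cite{DS}. The perturbations are small holes, as in the homogenization of Cioranescu and Murat \cite{CM}. Each hole contains a subsolution which absorbs a fixed fraction of the incoming flux, however small the coefficient of absorption is. For \(p_n<p<1\) these subsolutions are built recursively from a Green function whose harmonic measure has large dimension. The outcome resembles the contrast between the theorems of H\'elein \cite{Helein} and Rivi\`ere \cite{Riviere} on weakly harmonic maps. The pseudospheres of Lewis and Vogel \cite{LV} are an earlier use of Wolff's ideas to produce irregular solutions of a free boundary problem.

\section{\bf Riesz measures and the dimension of harmonic measure}\label{sec:dimension}

Multiplying \(u\) by \(\lambda^{-1/(1+p)}\), we take \(\lambda=1\) until Section~\ref{sec:one-pole}. We have \(1\le\beta_n\le2\), and \(p<p_n\) is equivalent to \(\gamma>\beta_n\). Write \(N_r(E)\) for the open \(r\)-neighborhood of a set \(E\), and \(\sigma_n\) for the area of the unit sphere. Put
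\[
 \Gamma(t)=\int_1^t\tau^{1-n}\dd\tau,\qquad \Gamma(x)=\Gamma(|x|).
\]
Then \(\Delta\Gamma\) is the point mass \(\sigma_n\) at the origin.

\subsection{Means of subharmonic functions}

Let \(v\ge0\) be subharmonic with Riesz measure \(\mu=\Delta v\), and let \(\bar v_r(x)\) be its mean over \(B_r(x)\). Then
\begin{equation}\label{eq:riesz}
 \bar v_r(x)=v(x)+\frac1{\sigma_n}\int_0^r\Big(1-\frac{t^n}{r^n}\Big)\mu(B_t(x))\,t^{1-n}\dd t .
\end{equation}
This formula and the sub-mean value inequality give
\begin{gather}
 \sup_{B_r(x)}v\le2^n\bar v_{2r}(x),\qquad \mu(B_r(x))\le Cr^{n-2}\,\bar v_{2r}(x),\label{eq:upper}\\
 0\le\bar v_r(x)-\bar v_s(x)\le Crs^{1-n}\mu(B_r(x))\qquad(0<s<r).\label{eq:lower}
\end{gather}

We use the following standard facts \cite{AG}. Extend the Green function of a domain by zero and take its upper semicontinuous regularization \(G\). Then \(G\) is subharmonic away from the pole, and its Riesz measure there is the harmonic measure \(\omega\). Outside the domain, \(G\) vanishes except on a polar set. Polar sets have dimension at most \(n-2\) and zero harmonic measure.

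\subsection{A uniform dimension estimate}

\begin{theorem}\label{thm:uniform}
For each \(\beta>\beta_n\) there are \(C,\theta>0\), depending only on \(n\) and \(\beta\), with the following property. If \(v\) is subharmonic in \(B_2\), \(0\le v\le1\) and \(\mu=\Delta v\), then
\[
 \mu\{x\in B_1:\bar v_r(x)\le r^\beta\}\le Cr^\theta\qquad(0<r\le1/2).
\]
\end{theorem}

Neither continuity of \(v\) nor harmonicity on \(\{v>0\}\) is required. The upper bound \(\dim\omega\le d_n\) enters only through the next lemma.

\begin{lemma}\label{lem:qualitative}
Let \(v\ge0\) be subharmonic in a ball \(B\), let \(F\subset B\) be compact, and let \(b>\beta_n\). If \(\bar v_r(x)\le Cr^b\) for all \(x\in F\) and \(r\le r_0\), then \(\mu(F)=0\).
\end{lemma}

\begin{proof}
We have \(v=0\) on \(F\). By \eqref{eq:upper}, \(\mu(B_r(x))\le Cr^{n-2+b}\) for \(x\in F\) and small \(r\). Hence \(\mu|_F\) vanishes on sets of dimension less than \(n-2+b\), and in particular on polar sets.

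Choose concentric balls \(F\subset B'\Subset B''\Subset B\). Let \(D\) be the component of \(B''\setminus F\) that contains \(B''\setminus B'\). Let \(G\) and \(\omega\) be its Green function and harmonic measure, with pole in \(B''\setminus\overline{B'}\). Since \(v\) is upper semicontinuous and vanishes on \(F\), the maximum principle gives \(v\le C'G\) in \(D\cap B'\). It also gives \(v=0\) on the other components of \(B''\setminus F\).

For \(\mu\)-almost every \(x\in F\) we have \(G(x)=0\). At such a point, \eqref{eq:riesz} for \(v\) and for \(G\) shows that \(\mu(B_t(x))\le C'\omega(B_t(x))\) along a sequence \(t\downarrow0\). The differentiation theorem \cite[Theorem~2.12]{Mattila} gives \(\mu|_F\ll\omega\). As \(\dim\omega\le d_n<n-2+b\), it follows that \(\mu(F)=0\).
\end{proof}

Let \(v\) be as in Theorem~\ref{thm:uniform} and fix \(b>\beta_n\). For \(x\in B_1\cap\operatorname{supp}\mu\) and \(k\ge1\), put
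\[
 z_k(x)=-\log_2\bar v_{2^{-k}}(x).
\]
These numbers are finite and nondecreasing in \(k\). Call \(k\) \emph{\(L\)-fast at \(x\)} if \(z_{k+j}(x)-z_k(x)\ge bj\) for \(j=1,\dots,L\).

\begin{lemma}\label{lem:window}
For every \(\eps>0\) there is \(L=L(n,b,\eps)\ge3\) with the following property. Let \(t\ge1\), and suppose that at each point of a set \(E\) the index \(k\) is \(L\)-fast and \(z_{k+1}-z_k\ge t\). Then
\[
 \mu\big(N_{2^{-k-L}}(E)\big)\le\min\{\eps,C2^{-t}\}\,\mu\big(N_{2^{-k}}(E)\big),
\]
where \(C\) depends only on \(n\).
\end{lemma}

\begin{proof}
We first claim that for each \(\eps'>0\) the following holds when \(L\) is large. If \(w\) is subharmonic in \(B_1\), \(0\le w\le1\), \(F\subset\overline{B}_{1/4}\), and \(\bar w_{2^{-j}}\le2^{-bj}\) on \(F\) for \(1\le j<L\), then
\begin{equation}\label{eq:compactness}
 \Delta w\big(N_{2^{1-L}}(F)\big)\le\eps' .
\end{equation}
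Otherwise take counterexamples \(w_L,F_L\) with \(L\to\infty\). Along a subsequence, \(w_L\) converges in \(L^1_{\rm loc}\) to a subharmonic function \(w\), the Riesz measures converge weakly, and \(\overline{F_L}\) converges to a compact set \(F\) in Hausdorff distance. The bounds on the means pass to the limit for all \(j\). Each closed neighborhood of \(F\) in \(B_1\) has \(\Delta w\)-measure at least \(\eps'\). Thus \(\Delta w(F)\ge\eps'\), which contradicts Lemma~\ref{lem:qualitative}.

Put \(\rho=2^{-k}\) and divide \(\R^n\) into congruent cubes \(Q\) of diameter \(\rho/8\). If \(Q\) meets \(E\), choose \(x_Q\in E\cap Q\) with \(V_Q:=\bar v_\rho(x_Q)\ge\frac12\sup_{E\cap Q}\bar v_\rho\). Since \(\bar v_{\rho/2}(x_Q)\le2^{-t}V_Q\le V_Q/2\), \eqref{eq:lower} gives
\begin{equation}\label{eq:thick}
 \rho^{n-2}V_Q\le C\mu(B_\rho(x_Q)).
\end{equation}
By \eqref{eq:upper} and the choice of \(x_Q\), the function \(w(y)=v(x_Q+\rho y/2)/(2^nV_Q)\) and the rescaled copy of \(E\cap Q\) satisfy the hypotheses of \eqref{eq:compactness}. Hence
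\[
 \mu\big(N_{2^{-L}\rho}(E\cap Q)\big)\le C\eps'\rho^{n-2}V_Q .
\]
The same neighborhood lies in \(B_{\rho/4}(x_Q)\), whose measure is at most \(C2^{-t}\rho^{n-2}V_Q\) by \eqref{eq:upper}. The balls \(B_\rho(x_Q)\) lie in \(N_\rho(E)\) and have bounded overlap. Sum over \(Q\), use \eqref{eq:thick}, and take \(\eps'=\eps/C\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Choose \(c>0\) with \(b=\beta-4c>\beta_n\). Set \(\Phi(0)=1\) and \(\Phi(t)=\min\{\eps,C2^{-t}\}\) for integers \(t\ge1\), with \(C\) from Lemma~\ref{lem:window}. Fix \(\eps\) so small that
\[
 \sum_{t\ge0}2^{t/2}\Phi(t)\le2^{c/4},
\]
and take the corresponding \(L\). Let \(2^{-N}\le r<2^{1-N}\). Since \(\mu(B_{3/2})\le C\), we may assume that \(N\) is large. It suffices to estimate the measure of the set of \(x\in B_1\cap\operatorname{supp}\mu\) with \(z_N(x)\ge\beta(N-1)\).

The points with \(z_1\ge cN\) are covered by boundedly many balls of radius \(1/4\) centered at such points. By \eqref{eq:upper} they have measure at most \(C2^{-cN}\).

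Let \(x\) be one of the remaining points. Start from the index \(k=1\). If \(k\) is \(L\)-fast, move to \(k+1\). If it is not, move to some \(k+j\) with \(1\le j\le L\) and \(z_{k+j}-z_k<bj\). Stop on reaching an index at least \(N\). Adding the increments gives
\[
 \beta(N-1)\le cN+b(N+L)+\sum_{k<N,\ k\text{ fast}}(z_{k+1}-z_k).
\]
The last sum is therefore at least \(2cN\) for large \(N\). Put \(t_k(x)=\lfloor z_{k+1}-z_k\rfloor\) if \(k\) is fast, and \(t_k(x)=0\) otherwise. Fast increments are at least \(b>1\), so \(\sum_{k<N}t_k\ge cN\). Some residue class \(J\) modulo \(L\) in \(\{1,\dots,N-1\}\) then satisfies \(\sum_{k\in J}t_k\ge cN/L\).

Fix \(J\) and the values \((t_k)_{k\in J}\), and let \(E\) be the set of points with these values. Apply Lemma~\ref{lem:window} at each \(k\in J\) with \(t_k\ge1\), and use inclusion of the neighborhoods when \(t_k=0\). This gives \(\mu(E)\le\mu(B_{3/2})\prod_{k\in J}\Phi(t_k)\). Summing over \(J\) and over the admissible values, we bound the total measure by
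\[
 CL\,2^{-cN/(2L)}\Big(\sum_{t\ge0}2^{t/2}\Phi(t)\Big)^{N/L+1}\le C'2^{-cN/(4L)} .\qedhere
\]
\end{proof}

\section{\bf Regularity below the threshold}\label{sec:regularity}

\subsection{The regularity theorem}

Only a differential inequality is needed.

\begin{theorem}\label{thm:regularity}
Let \(0<p<p_n\). Suppose that \(u\ge0\) and \(\Delta u\) belong to \(L^1_{\rm loc}(\Omega)\), and that
\begin{equation}\label{eq:inequality}
 0\le\Delta u\le u^{-p}\one_{\{u>0\}}\qquad\text{a.e.}
\end{equation}
Then \(u\in C^{1,\gamma-1}_{\rm loc}(\Omega)\). Whenever \(B_{8r}(x)\subset\Omega\),
\begin{equation}\label{eq:harnack-morrey}
 \sup_{B_r(x)}u\le C\big(u(x)+r^\gamma\big),\qquad
 \int_{B_r(x)}\Delta u\le Cr^{n-2+\gamma},
\end{equation}
with \(C=C(n,p)\). If \(\Delta u=u^{-p}\one_{\{u>0\}}\), then \(u\) is stationary, that is,
\[
 \operatorname{div}T_u=0\ \text{ in }\Omega,\qquad
 T_u=\Big(|\nabla u|^2+\frac2{1-p}u^{1-p}\Big)I-2\nabla u\otimes\nabla u .
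\]
\end{theorem}

A multiple of \(|x_1|^\gamma\) is a weak solution, so the H\"older exponent is optimal.

\subsection{Smallness of the absorbed mass}

\begin{lemma}\label{lem:small-mass}
Let \(0<p<p_n\). There is \(\kappa\in(0,1)\), depending only on \(n\) and \(p\), such that \eqref{eq:inequality} and \(0\le u\le S\) in \(B_{2r}(x)\) imply
\[
 \int_{B_r(x)}\Delta u\le Cr^{n-2+\gamma\kappa}S^{1-\kappa}.
\]
\end{lemma}

\begin{proof}
The scaling \(r^{-\gamma}u(x+r\,\cdot)\) preserves \eqref{eq:inequality}, so let \(x=0\) and \(r=1\). For \(S\le1\) the claim follows from \eqref{eq:upper}. For \(S>1\) put \(v=u/S\), \(\mu=\Delta v\) and \(\eps=S^{-1-p}<1\). The measure \(\mu\) has density at most \(\eps v^{-p}\) and does not charge \(\{v=0\}\). Hence \(\mu(B_1)\) is the sum of the measures of
\[
 E_h=\{y\in B_1:h<v(y)\le2h\},\qquad h=2^{-1},2^{-2},\dots
\]
Clearly \(\mu(E_h)\le C\eps h^{-p}\).

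For a second bound choose \(\beta\in(\beta_n,\gamma)\), and for small \(h\) put \(s=(4h)^{1/\beta}\). The part of \(E_h\) where \(\bar v_s\le4h\) has measure at most \(Cs^\theta\), by Theorem~\ref{thm:uniform}. On the rest of \(E_h\) we have \(\bar v_s-v>2h\). Formula \eqref{eq:riesz} and Fubini's theorem give
\[
 \int_{B_1}(\bar v_s-v)\le Cs^2\mu(B_{3/2})\le Cs^2,
\]
so this part has volume at most \(Cs^2/h\). Therefore
\[
 \mu(E_h)\le Ch^{\theta/\beta}+Ch^{2/\beta-1-p}\le Ch^{\theta'} ,
\]
where \(\theta'>0\) because \(\beta<\gamma\). After enlarging \(C\), this holds for all \(h\). Summing the smaller of the two bounds gives \(\mu(B_1)\le C\eps^{\theta'/(p+\theta')}\). Multiply by \(S\) to conclude.
\end{proof}

\subsection{The Harnack inequality and the Morrey bound}

\begin{proof}[Proof of Theorem~\ref{thm:regularity}]
We prove the first bound in \eqref{eq:harnack-morrey} under the weaker assumption \(\overline B_{2r}(x)\subset\Omega\). Take \(x=0\), \(r=1\), and write \(S(R)=\sup_{B_R}u\) and \(\mu=\Delta u\). For \(1\le R<R'\le2\) put \(t=(R'-R)/4\). Lemma~\ref{lem:small-mass} and \eqref{eq:riesz} give
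\[
 \bar u_t(0)\le u(0)+CS(R')^{1-\kappa}.
\]
Covering \(B_{R+t}\) by balls of radius \(t\), the lemma also gives \(\mu(B_{R+t})\le Ct^{-n}S(R')^{1-\kappa}\). The sub-mean value inequality gives \(S(R)\le Ct^{-n}\bar u_{R+t}(0)\). By \eqref{eq:lower} and Young's inequality,
\[
 S(R)\le Ct^{-3n}\big(u(0)+S(R')^{1-\kappa}\big)
 \le\tfrac12S(R')+C(R'-R)^{-3n/\kappa}\big(u(0)+1\big).
\]
Iterate along \(R_j=2-q^j\), where \(q<1\) and \(q^{3n/\kappa}>1/2\). Since \(S(2)<\infty\), we obtain \(S(1)\le C(u(0)+1)\).

If \(u\ge r^\gamma\) on \(B_r(x)\), the second bound follows from \eqref{eq:inequality} and \(p\gamma=2-\gamma\). Otherwise there is \(y\in B_r(x)\) with \(u(y)<r^\gamma\). The first bound on \(B_{3r}(y)\) gives \(u\le Cr^\gamma\) on \(B_{2r}(x)\), and \eqref{eq:upper} applies.

Put \(\alpha=\gamma-1\in(0,1)\), so that the Morrey exponent is \(n-1+\alpha\). Consider the gradient of a localized Newtonian potential of \(\Delta u\) at two points at distance \(\rho\). The dyadic shells of radius \(s\le\rho\) contribute \(O(s^\alpha)\) each to the difference. Those of radius \(s>\rho\) contribute \(O(\rho s^{\alpha-1})\) each. Both sums are \(O(\rho^\alpha)\), and the rest of \(u\) is harmonic. Hence \(u\in C^{1,\alpha}_{\rm loc}\).

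A nonnegative \(C^{1,\alpha}\) function satisfies \(|\nabla u|\le Cu^{\alpha/\gamma}\) on compact sets. Thus \(|T_u|\le Cu^{1-p}\) locally. If \(\Delta u=u^{-p}\one_{\{u>0\}}\), then \(u\) is smooth in the open set \(\{u>0\}\), and \(\operatorname{div}T_u=0\) there. Let \(\chi\) be smooth, zero on \([0,1]\) and one on \([2,\infty)\). Test with \(\chi(u/h)\xi\), where \(\xi\) is a smooth compactly supported vector field. The term containing \(\chi'\) is bounded by
\[
 C\int_{\operatorname{supp}\xi\cap\{0<u<2h\}}u^{-p},
\]
which tends to zero with \(h\). Since \(T_u=0\) on \(\{u=0\}\), stationarity follows.
\end{proof}

\section{\bf Absorbers and their insertion}\label{sec:insertion}

In this section \(p>0\) is arbitrary. An \emph{\(\eps\)-absorber} is a smooth positive function \(g\) on \(\overline B_3\) with
\[
 \Delta g\ge\eps g^{-p},\qquad g\ge\Gamma(2)\ \text{ on }\partial B_2,\qquad g\le\Gamma(3)\ \text{ on }\partial B_3 .
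\]
Comparing spherical means on the two spheres gives \(\int_{B_2}\Delta g\le\sigma_n\). The efficiency
\[
 \cA(\eps)=\sup_g\frac\eps{\sigma_n}\int_{B_2}g^{-p},
\]
with the supremum over \(\eps\)-absorbers, is therefore at most one. Fix \(C_1\) with \(C_1\Gamma(2)\ge5\) and \(C_1(\Gamma(3)-\Gamma(2))\ge5\), and put
\begin{equation}\label{eq:quadratic}
 q(x)=|x|^2+C_1\Gamma(2)-4\ge1 .
\end{equation}
Then \(q/C_1\) is an \(\eps\)-absorber for small \(\eps\). In particular \(\cA(\eps)\ge c\eps\) for small \(\eps\).

We call \(\Delta v-\eps v^{-p}\) the \emph{defect} of a subsolution \(v\). The next two lemmas direct almost all of the defect into rescaled absorbers. Their constants depend only on \(n\) and \(p\).

\subsection{Insertion in one ball}

\begin{lemma}\label{lem:ball}
There are \(M_0,C_0\ge2\) with the following property. Let \(M\ge M_0\), \(0<\rho\le M^{-C_0}\) and \(0<\eps\le M\), and let \(f\in[M^{-1},M]\) be a constant. Suppose that \(v\) is smooth on \(\overline B_\rho\) and
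\[
 M^{-1}\le v\le M,\qquad|\nabla v|\le M,\qquad\Delta v\ge\eps v^{-p}+f .
\]
Then there are \(A>0\) and \(0<r\le\rho^{1+1/n}/4\) such that \(m=\sigma_nAr^{n-2}\) and \(\eps'=\eps r^2A^{-1-p}\) satisfy
\[
 (1-C/M)f|B_\rho|\le m\le f|B_\rho|,\qquad\eps'\le\rho\eps,\qquad \eps'\ge\rho^7\eps\ \text{ if }n\ge3 .
\]
For every \(\eps'\)-absorber \(g\) there is a smooth function \(\tilde v\), equal to \(v\) near \(\partial B_\rho\), with
\[
 0<\tilde v\le v,\qquad\Delta\tilde v\ge\eps\tilde v^{-p},\qquad\tilde v=Ag(\cdot/r)\ \text{ in }B_{2r},
\]
and \(v-\tilde v\le\rho^{1/2}\) for \(|x|\ge\rho^{1+1/n}\).
\end{lemma}

\begin{proof}
Each smallness condition below holds once \(M_0\) and \(C_0\) are large. Put \(\delta=1/M\). Let \(R=\rho^{(n-1)/(n-2)}\) if \(n\ge3\), and \(R=\rho^{3+p}\) if \(n=2\). Choose a radial \(\phi\in C_c^\infty(B_1)\) with \(0\le\phi\le1\) and \(\phi=1\) on \(B_{1-\delta}\), and write \(\phi_s=\phi(\cdot/s)\). With \(m_1=(1-\delta)f\int\phi_\rho\) and \(\boldsymbol\delta_0\) the unit mass at zero, set
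\[
 \nu=(1-\delta)m_1\boldsymbol\delta_0+\delta m_1\frac{\phi_R}{\int\phi_R}-(1-\delta)f\phi_\rho,\qquad\Psi=\sigma_n^{-1}\Gamma*\nu .
\]
The measure \(\nu\) is radial with total mass zero. Thus \(\Psi\) is radial, vanishes near \(\partial B_\rho\), and satisfies \(\Psi'(t)=\nu(B_t)/(\sigma_nt^{n-1})\). We have \(0\le\nu(B_t)\le m_1\) for all \(t\), and \(\nu(B_t)\ge(1-2\delta)m_1\) for \(t\le R\). In particular \(\Psi\le0\), and the choice of \(R\) gives
\begin{equation}\label{eq:outer}
 |\Psi(t)|\le CM\rho\le\rho^{1/2}\qquad(t\ge R/2).
\end{equation}

Put \(2c_0=\Gamma(3)-\Gamma(2)\) and \(A=A(r)=(1-3\delta)m_1r^{2-n}/\sigma_n\). Choose \(r\in(0,R/4)\) with
\begin{equation}\label{eq:inner-match}
 v(0)+\Psi(2r)=A\big(\Gamma(2)-c_0\delta\big).
\end{equation}
This is possible by continuity. The left side tends to \(-\infty\) as \(r\downarrow0\), while the right side is positive. At \(r=R/4\) the left side is at least \(M^{-1}-CM\rho\), and the right side is at most \(CM\rho\). The lower bound for \(\nu(B_t)\) gives \(\Psi(3r)-\Psi(2r)\ge2c_0(1+\delta)A\), so
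\begin{equation}\label{eq:outer-match}
 v(0)+\Psi(3r)\ge A\big(\Gamma(3)+c_0\delta\big).
\end{equation}
If \(n\ge3\), then \(0\le-\Psi(2r)\le CA\), so \(A\asymp v(0)\) and \(r^{n-2}\asymp f\rho^n/v(0)\). If \(n=2\), then \(A\asymp f\rho^2\) and \(r\le\rho^{3+p}\). The assertions about \(m\) and \(\eps'\) follow. In both cases
\[
 |v-v(0)|\le MR\le\tau:=c_0\delta A/4\qquad\text{in }B_R .
\]

We claim that \(w=v+\Psi\) is positive and satisfies \(\Delta w\ge\eps w^{-p}\) for \(2r\le|x|\le\rho\). For \(|x|\ge R/2\), \eqref{eq:outer} gives \(\eps w^{-p}\le\eps v^{-p}+\delta f\le\Delta w\). For \(2r\le|x|\le R/2\), \eqref{eq:inner-match} gives \(w\ge A\Gamma(2)/2\). There the middle term of \(\nu\) gives
\[
 \Delta w\ge cM^{-2}(\rho/R)^n\ge M\big(A\Gamma(2)/2\big)^{-p}\ge\eps w^{-p}.
\]

The function \(g_r=Ag(\cdot/r)\) satisfies \(\Delta g_r\ge\eps g_r^{-p}\). By \eqref{eq:inner-match} and \eqref{eq:outer-match}, \(g_r-w\ge3\tau\) on \(\partial B_{2r}\) and \(w-g_r\ge3\tau\) on \(\partial B_{3r}\). Let \(\chi\) be smooth and convex, with \(\chi(s)=|s|\) for \(|s|\ge\tau\). Define \(\tilde v=g_r\) in \(B_{2r}\), \(\tilde v=w\) outside \(B_{3r}\), and
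\[
 \tilde v=\tfrac12\big(w+g_r+\chi(w-g_r)\big)\qquad\text{in }B_{3r}\setminus B_{2r}.
\]
This function is smooth. In the annulus it dominates \(w\) and \(g_r\), and its Laplacian dominates a convex combination of \(\Delta w\) and \(\Delta g_r\). Hence \(\Delta\tilde v\ge\eps\tilde v^{-p}\) throughout \(B_\rho\).

Outside \(B_{3r}\) we have \(\tilde v\le v\) because \(\Psi\le0\). Inside, the maximum principle gives \(\tilde v\le v(0)+\tau+\Psi(3r)\). This is at most \(v(0)-\tau\le v\), since
\[
 -\Psi(3r)\ge\Psi(4r)-\Psi(3r)\ge A\big(\Gamma(4)-\Gamma(3)\big)\ge2\tau .
\]
The last assertion of the lemma follows from \eqref{eq:outer}.
\end{proof}

\subsection{Insertion in a cube}

\begin{lemma}\label{lem:cube}
There are \(M_1,C_2\) with the following property. Let \(Q\) be a closed cube of side \(\ell\), let \(h,\eps>0\) and \(M\ge M_1\), and suppose that \(\bar\eps:=\eps\ell^2h^{-1-p}\le M\). Let \(v\) and \(f\ge0\) be smooth on \(Q\), with
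\[
 \Delta v\ge\eps v^{-p}+f,\qquad v\ge h/M,\qquad
 \max\{v,\ \ell|\nabla v|,\ \ell^2f,\ \ell^3|\nabla f|\}\le Mh .
\]
Then there are finitely many \(m_j,\eps_j>0\) with
\[
 \int_Qf-\frac{h\ell^{n-2}}M\le\sum_jm_j\le\int_Qf,\qquad
 \eps_j\le\frac{\bar\eps}M,\qquad\eps_j\ge M^{-C_2}\bar\eps\ \text{ if }n\ge3 .
\]
For any \(\eps_j\)-absorbers \(g_j\) there is a smooth \(\tilde v\), equal to \(v\) near \(\partial Q\), with \(0<\tilde v\le v\) and \(\Delta\tilde v\ge\eps\tilde v^{-p}\). Moreover, there is a set \(Z\subset Q\) with \(|Z|\le\ell^n/M\) such that \(v-\tilde v\le h/M\) off \(Z\) and
\begin{equation}\label{eq:absorbed}
 \eps\int_Z\tilde v^{-p}\ge\sum_jm_j\,\frac{\eps_j}{\sigma_n}\int_{B_2}g_j^{-p}.
\end{equation}
\end{lemma}

\begin{proof}
By scaling we may assume \(\ell=h=1\). We need a packing by balls with polynomial control of the radii. Remove the inscribed ball from a unit cube and divide the rest into Whitney cubes of sides \(\ell_i\). Those with \(\ell_i\le t\) have total volume \(O(t)\), and \(\sum\ell_i^n<1\). Hence \(\sum\ell_i^{n-\theta}<1\) for some \(\theta>0\). Repeating the construction in each Whitney cube fills the unit cube, up to a null set, with disjoint balls whose radii satisfy \(\sum\rho_j^{n-\theta}<\infty\). For small \(\delta\), the balls of radius at least \(\delta^{2/\theta}\) therefore cover all but volume \(\delta\).

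Divide \(Q\) into equal cubes with side between \(\frac12M^{-3C_0}\) and \(M^{-3C_0}\), and use this packing in each with \(\delta=M^{-3}\). We obtain finitely many disjoint balls with radii in \([M^{-C},M^{-3C_0}]\). Let \(f_j\) be the infimum of \(f\) on the \(j\)-th ball. On each ball with \(f_j\ge M^{-3}\), apply Lemma~\ref{lem:ball} with \(M^3\) in place of \(M\).

There are four losses in \(\int_Qf\): the uncovered set, the discarded balls, the oscillation of \(f\) on each ball, and the factor \(1-C/M^3\). Each is \(O(M^{-2})\). Let \(Z\) be the union of the concentric balls of radii \(\rho_j^{1+1/n}\). Then \eqref{eq:absorbed} follows from the identity
\[
 \eps\int_{B_{2r}}\big(Ag(x/r)\big)^{-p}\dd x=Ar^{n-2}\eps'\int_{B_2}g^{-p}.\qedhere
\]
\end{proof}

\section{\bf Efficient absorbers above the threshold}\label{sec:absorbers}

\begin{theorem}\label{thm:absorbers}
If \(p>p_n\) or \(p\ge1\), then \(\liminf_{\eps\downarrow0}\cA(\eps)>0\).
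\end{theorem}

Since \(p_2=1\), there are two cases: \(p\ge1\) with \(n\ge2\), and \(p_n<p<1\) with \(n\ge3\).

\subsection{A one-dimensional wall for \texorpdfstring{\(p\ge1\)}{p at least 1}}

\begin{proof}[Proof of Theorem~\ref{thm:absorbers} for \(p\ge1\)]
Put \(c_1=\min\{4^{1-n}/2,\Gamma(2)/3\}\) and
\[
 z(x)=\max\big\{\tfrac12\big(\Gamma(x)+\Gamma(5/2)\big),\ c_1|x_1|\big\}\qquad(x\in B_4).
\]
This function is nonnegative, Lipschitz and subharmonic, and \(|\nabla z|\ge c_1\) almost everywhere. It equals \(c_1|x_1|\) on a ball \(B_{r_1}\) with \(r_1<1\). Also \(z>\Gamma(2)\) on \(\partial B_2\) and \(z<\Gamma(3)\) on \(\partial B_3\).

Let \(\eta=\eps/c_1^2\). Since \(p\ge1\), there is \(y_0>0\) with \(2\eta\int_{y_0}^1s^{-p}\dd s=1\). Let \(Y\) be the even solution of \(Y''=\eta Y^{-p}\) with \(Y(0)=y_0\). Then
\[
 (Y')^2=1+2\eta\int_1^Ys^{-p}\dd s .
\]
Define \(y_1\) by \(2\eta\int_{y_1}^1s^{-p}\dd s=3/4\), so that \(y_1\to0\) as \(\eps\to0\). The solution reaches the value \(y_1\) with slope \(1/2\). Until then \(Y''\ge\eta y_1^{-p}\), so this happens within time
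\[
 \frac{y_1^p}{2\eta}=\frac43y_1^p\int_{y_1}^1s^{-p}\dd s\le\frac43y_1\log\frac1{y_1}\longrightarrow0 .
\]
Afterwards \(Y'\ge1/2\), and \(Y'\to1\) uniformly while \(Y\) stays in a compact subset of \((0,\infty)\). Thus \(Y(t)\to|t|\) locally uniformly.

The positive Lipschitz function \(g=Y(z)\) satisfies \(\Delta g\ge Y''(z)|\nabla z|^2\ge\eps g^{-p}\) in distributions. For small \(\eps\) it satisfies the two boundary inequalities strictly. On \(B_{r_1}\) we have \(\Delta g=\eps g^{-p}\), so
\[
 \liminf_{\eps\downarrow0}\ \eps\int_{B_{r_1}}g^{-p}\ge\Delta(c_1|x_1|)(B_{r_1})>0 .
\]
By Jensen's inequality, mollification preserves \(\Delta g\ge\eps g^{-p}\). Sufficiently fine mollifications of \(g\) are the required absorbers.
\end{proof}

\subsection{A recursion for \texorpdfstring{\(p_n<p<1\)}{p between the threshold and 1}}

Near a point where a Green function decays like \(r^\beta\) with \(\beta>\gamma\), rescaling increases the effective coefficient \(\eps\). This happens on only part of the flux. We arrange that the gain on this part outweighs, on average, the cost of processing the rest.

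\begin{lemma}\label{lem:recursion}
Let \(n\ge3\) and \(p_n<p<1\). There is \(c\in(0,1)\) such that, for every large \(t\), there are finitely many \(w_j>0\) and \(t_j\ge t/2\) with
\[
 1-e^{-ct}\le\sum_jw_j\le1,\qquad\sum_jw_jt_j\le(1-c)t,\qquad
 \cA(e^{-t})\ge\sum_jw_j\cA(e^{-t_j}).
\]
\end{lemma}

\begin{proof}
Put \(b_0=\beta_n(1+p)-2>0\). Let \(\kappa>0\) be small, depending only on \(n\) and \(p\), with \(\beta=\beta_n-\kappa>\gamma>1\). Constants \(C_*\) depend only on \(n\) and \(p\). Other constants may also depend on the choices in the first two steps, but not on \(t\).

\smallskip
\emph{Step 1: a model function.}
Choose a domain with \(\dim\omega>n-2+\beta\). The set where the upper \((n-2+\beta)\)-density of \(\omega\) exceeds one has dimension at most \(n-2+\beta\) \cite[Theorem~6.9]{Mattila}. Its complement therefore has positive harmonic measure. The extended Green function \(G\) vanishes \(\omega\)-almost everywhere, so \eqref{eq:riesz} gives \(\bar G_r(x)=O(r^\beta)\) on a set of positive harmonic measure.

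Translate, dilate and multiply \(G\) by a constant. We obtain a subharmonic function \(w\) on \(B_2\), with \(0\le w\le\Gamma(5/4)\), which has this decay on a subset of \(B_{1/2}\) of positive Riesz measure. Let \(W=\max\{w,\Gamma\}\) in \(B_2\) and \(W=\Gamma\) elsewhere. Then \(W\ge0\) is subharmonic, \(W=w\) in \(B_1\), and \(W=\Gamma\) outside \(B_{5/4}\). Its Riesz measure \(\mu\) has mass \(\sigma_n\), and \(W=\sigma_n^{-1}\Gamma*\mu\).

Apply Theorem~\ref{thm:uniform} to \(W/\Gamma(2)\) with exponent \(\beta_n+\kappa\), and use the Borel--Cantelli lemma at dyadic radii. We find a compact \(E\subset B_{1/2}\) with \(m_0:=\mu(E)>0\) and
\begin{equation}\label{eq:two-sided}
 cr^{\beta+2\kappa}\le\bar W_r(x)\le Cr^\beta\qquad(x\in E,\ 0<r\le1).
\end{equation}
For \(s=c'r^{1+2\kappa/\beta}\) with small \(c'\), this gives \(\bar W_s(x)\le\bar W_r(x)/2\). Then \eqref{eq:lower} yields \(\mu(B_r(x))\ge cr^{n-2+\beta+2n\kappa}\) for \(x\in E\). Consequently
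\begin{equation}\label{eq:count}
 N_r(E)\text{ meets at most }Cr^{2-n-\beta-2n\kappa}\text{ cubes of a grid of side }r .
\end{equation}

\smallskip
\emph{Step 2: smoothing at two scales.}
Fix \(s\in(0,1/8)\) with \(\mu(N_{5s}(E)\setminus E)\le\kappa m_0\). Let \(\mu_1\) be the restriction of \(\mu\) to \(N_{2s}(E)\), and let \(\mu_2=\mu-\mu_1\). Let \(\varphi_r\) be the standard radial mollifier of radius \(r\). For small dyadic \(r\) set
\[
 f_r=\mu_1*\varphi_r+\mu_2*\varphi_s,\qquad W_r=\sigma_n^{-1}\Gamma*f_r .
\]
The difference \(\Gamma*\varphi_r-\Gamma\) is positive in \(B_r\) and zero outside. Thus \(W_r\ge W\ge0\), \(W_r=\Gamma\) outside \(B_{3/2}\), and \(W_r=W*\varphi_r\) in \(N_s(E)\). Outside \(N_{3s}(E)\), the functions \(f_r\) and \(W_r\) do not depend on \(r\), and \(W_r>0\) wherever \(f_r>0\).

We cover the support of \(f_r\) by three families of dyadic cubes in \(B_2\) with disjoint interiors.
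\begin{itemize}
\item Family I consists of the cubes of side \(r\) that meet \(N_r(E)\).
\item Family III is a fixed finite family of closed cubes of a fixed side \(\ell_0\), contained in \(\{f_r>0\}\setminus\overline{N_{3s}(E)}\). It carries all but \(\kappa m_0\) of the mass of \(f_r\) outside \(\overline{N_{3s}(E)}\).
\item Family II consists of the remaining cubes of side \(r\) that meet \(B_{3/2}\).
\end{itemize}
The mollification of \(\mu|_E\) lies in family I. The rest of the mass in \(\overline{N_{3s}(E)}\) comes from \(N_{5s}(E)\setminus E\). Hence
\begin{equation}\label{eq:family-masses}
 \int_{\rm I}f_r\ge m_0,\qquad\int_{\rm II}f_r\le2\kappa m_0,\qquad\int_{\rm III}f_r\le\sigma_n .
\end{equation}

\smallskip
\emph{Step 3: insertion.}
Let \(\eps=e^{-t}\) and take \(r\) dyadic with \(\eps^{1/8}\le r<2\eps^{1/8}\). Since \(\beta(1+p)\le4\), we have \(r^{\beta(1+p)}\ge\eps^{1/2}\). With \(q\) from \eqref{eq:quadratic}, put
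\[
 v=(1-C_1r^\beta)W_r+r^\beta q,\qquad f=(1-C_1r^\beta)f_r .
\]
Then \(v\ge r^\beta\) and \(\Delta v=f+2nr^\beta\ge f+\eps v^{-p}\). Also \(v=\Gamma(2)\) on \(\partial B_2\) and \(v\le\Gamma(3)\) on \(\partial B_3\). So \(v\) is an \(\eps\)-absorber, and it remains one after insertions in the cubes. Apply Lemma~\ref{lem:cube} in every cube, with these parameters:
\[
 \begin{array}{c|c|c|c|c}
 \text{family}&\ell&h&M&\bar\eps\\\hline
 \rm I&r&r^\beta&r^{-(2n+1)\kappa}&\eps r^{2-\beta(1+p)}\\
 \rm II&r&1&r^{-n-1}&\eps r^2\\
 \rm III&\ell_0&1&r^{-\kappa m_0}&\eps\ell_0^2
 \end{array}
\]
The hypotheses hold for large \(t\). In family I, \eqref{eq:two-sided} and \eqref{eq:upper} give \(W\le Cr^\beta\) within distance \(r\) of the cube. Hence the derivatives of order \(k\) of \(W_r=W*\varphi_r\) are \(O(r^{\beta-k})\). In family II, use \(r^\beta\le v\le C\) and the bound \(O(r^{2-n-k})\) for the derivatives of order \(k\ge1\). In family III, \(v\) is bounded below and its derivatives are bounded, independently of \(r\).

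By \eqref{eq:count}, the losses \(h\ell^{n-2}/M\) add up to \(O(r^\kappa)\) in family I. They add up to \(O(r^{n-1})\) in family II and to \(O(r^{\kappa m_0})\) in family III. Put \(w_j=m_j/\sigma_n\) and \(t_j=\log(1/\eps_j)\). Then \(1-e^{-ct}\le\sum w_j\le1\) for some \(c>0\) and all large \(t\). Since \(\bar\eps\le\eps^{1/2}\) in each family, \(t_j\ge t/2\). Inserting nearly optimal absorbers and using \eqref{eq:absorbed} gives the inequality for \(\cA\).

Finally, write \(\Lambda=\log(1/r)\ge t/8-\log2\). The bound \(\eps_j\ge M^{-C_2}\bar\eps\) gives
\[
 t_j-t\le
 \begin{cases}
 -(b_0-C_*\kappa)\Lambda&\text{in family I},\\
 C_*\Lambda&\text{in family II},\\
 C_*\kappa m_0\Lambda&\text{in family III}.
 \end{cases}
\]
With \eqref{eq:family-masses}, this implies
\[
 \sum_jm_j(t_j-t)\le-\big(b_0-C_*\kappa-o(1)\big)m_0\Lambda\qquad(t\to\infty).
\]
Choose \(\kappa\) at the outset so that \(C_*\kappa\le b_0/2\). Then \(\sum w_jt_j\le(1-c)t\), after decreasing \(c\).
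\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:absorbers} for \(p_n<p<1\)]
Write \(a(t)=\cA(e^{-t})\). Take \(t_0\ge2\) so large that Lemma~\ref{lem:recursion} applies for \(t\ge t_0\), and that
\begin{equation}\label{eq:barrier}
 S+\frac{S^2}{(1-c)t}\ge1+\frac1t\qquad\text{for }t\ge t_0\text{ and }1-e^{-ct}\le S\le1 .
\end{equation}
Increasing \(t_0\) if necessary, the absorber \(q/C_1\) gives \(\eta>0\) with \(a\ge2\eta\) on \([t_0/2,t_0]\). For \(\tau>0\) put
\[
 H(t)=a(t)-\eta(1+1/t)+\tau t,\qquad I=\inf_{t\ge t_0/2}H(t)\ge-2\eta .
\]
We have \(H\ge0\) on \([t_0/2,t_0]\). Suppose that \(I<0\), and let \(t>t_0\) and \(S=\sum w_j\). By Cauchy--Schwarz, \(\sum w_j/t_j\ge S^2/((1-c)t)\). The recursion and \eqref{eq:barrier} then give
\[
 a(t)\ge\sum_jw_j\big(I+\eta(1+1/t_j)-\tau t_j\big)\ge I+\eta(1+1/t)-\tau(1-c)t .
\]
Thus \(H(t)\ge I+c\tau t_0\) for all \(t>t_0\), which contradicts the definition of \(I\). Hence \(I\ge0\). Letting \(\tau\downarrow0\), we obtain \(a(t)\ge\eta\) for all \(t\ge t_0/2\).
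\end{proof}

\section{\bf Discontinuous solutions and the one-pole problem}\label{sec:wild}

\subsection{Weak solutions below a strict subsolution}

\begin{theorem}\label{thm:wild}
Let \(p>p_n\) or \(p\ge1\), and let \(\Omega\subset\R^n\) be bounded, open and nonempty. Let \(v\) be smooth and positive near \(\overline\Omega\), with \(\Delta v>v^{-p}\) in \(\Omega\). For every \(\delta>0\) there are uncountably many weak solutions of \(\Delta u=u^{-p}\) in \(\Omega\) with
\[
 u\le v,\qquad u-v\in H^1_0(\Omega),\qquad\|u-v\|_{L^1(\Omega)}<\delta,
\]
and with essential infimum zero on every ball in \(\Omega\). Each is discontinuous at every point where it is positive. Its zero set is a dense \(G_\delta\) of measure zero. The extension of \(u-v\) by zero satisfies
\begin{equation}\label{eq:extension}
 \Delta(u-v)=(u^{-p}-\Delta v)\one_\Omega\qquad\text{in }\R^n .
\end{equation}
\end{theorem}

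A large multiple of \(1+|x|^2\) is an admissible \(v\) on any such \(\Omega\).

\begin{proof}
Let \(X_0\) be the set of smooth \(w\) with
\[
 0<w\le v,\qquad w-v\in C_c^\infty(\Omega),\qquad\Delta w\ge w^{-p}.
\]
It is convex and contains \(v\). Its closure \(X\) in \(L^1(\Omega)\) is a complete metric space. For \(w\in X_0\) we have \(\int_\Omega\Delta w=\int_\Omega\Delta v\), and
\[
 \int_\Omega|\nabla(w-v)|^2=\int_\Omega(v-w)(\Delta w-\Delta v)\le\sup_\Omega v\int_\Omega\Delta v .
\]
Thus \(X\subset v+H^1_0(\Omega)\). Define the total defect
\[
 \mathcal D(u)=\int_\Omega\Delta v-\int_\Omega u^{-p}\qquad(u\in X).
\]
By Fatou's lemma, \(\mathcal D\) is nonnegative and upper semicontinuous on \(X\). In particular every \(u\in X\) is positive almost everywhere.

If \(w_k\in X_0\) and \(w_k\to u\), the measures \(\one_\Omega\Delta w_k\) converge to \(\Delta(u-v)+\one_\Omega\Delta v\) in \(\R^n\). The limit has mass \(\int_\Omega\Delta v\), and it dominates \(\one_\Omega u^{-p}\) by Fatou's lemma. Hence \(\mathcal D(u)=0\) implies \eqref{eq:extension}, and then \(u\) is a weak solution.

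By Theorem~\ref{thm:absorbers} there is \(\eta>0\) with \(\cA(\eps)>\eta\) for all small \(\eps\). Let \(w\in X_0\) and \(f=\Delta w-w^{-p}\), so that \(\int_\Omega f=\mathcal D(w)\). Let \(U\subset\Omega\) be a finite union of closed cubes with disjoint interiors. Apply Lemma~\ref{lem:cube} in each cube, with \(\eps=h=1\) and \(M\to\infty\). The numbers \(\eps_j\) tend to zero uniformly, so we can insert absorbers of efficiency at least \(\eta\). We obtain \(w_M\in X_0\) and sets \(Z_M\subset U\) with
\[
 w_M\le w,\qquad w_M\to w\text{ in }L^1,\qquad|Z_M|\to0,\qquad
 \liminf_{M\to\infty}\int_{Z_M}w_M^{-p}\ge\eta\int_Uf .
\]
It follows that
\begin{equation}\label{eq:perturbation}
 \limsup_{M\to\infty}\mathcal D(w_M)\le\mathcal D(w)-\eta\int_Uf,\qquad
 \min_Uw_M\to0\ \text{ if }\int_Uf>0 .
\end{equation}

If \(\mathcal D(w)>0\), we can choose \(U\) to carry more than half of the defect. An arbitrarily small perturbation then lowers \(\mathcal D\) by the factor \(1-\eta/2\). Finitely many such steps show that each open set \(\{\mathcal D<1/k\}\) is dense in \(X\).

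For a ball \(B\subset\Omega\), let \(O_{B,k}\) be the set of \(u\in X\) with \(|B\cap\{u<1/k\}|>0\). It is open in \(X\). For \(w\in X_0\) and \(0<\tau<1\), the function \((1-\tau)w+\tau v\) belongs to \(X_0\) and has positive defect at every point. Applying \eqref{eq:perturbation} to it with \(U\subset B\) shows that \(O_{B,k}\) is dense.

Intersect these sets over all \(k\) and all rational balls. By Baire's theorem, the intersection is a dense \(G_\delta\) in \(X\). It consists of weak solutions that satisfy \eqref{eq:extension} and have essential infimum zero on every ball. The space \(X\) is convex and has more than one point, since \(\mathcal D(v)>0\). It therefore has no isolated points, and every neighborhood of \(v\) contains uncountably many of these solutions.

For each of them the sets \(\{u<1/k\}\) are open by upper semicontinuity, and they are dense. Their intersection \(\{u=0\}\) is a dense \(G_\delta\), and it is null because \(u^{-p}\in L^1\). Its density makes \(u\) discontinuous wherever \(u>0\).
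\end{proof}

Changing \(u\) on a null set does not help. Any representative must vanish at each of its points of continuity, so it is discontinuous almost everywhere.

\subsection{Weak solutions with one boundary pole}\label{sec:one-pole}

Let \(\Omega\) be bounded, let \(G_\Omega\) be its Green operator, and let \(K\) be a Martin kernel at \(O\in\partial\Omega\). Write \(d\) for the distance to the boundary. We restore \(\lambda>0\) and consider measurable solutions, positive almost everywhere, of
\begin{equation}\label{eq:one-pole}
 u+\lambda G_\Omega[u^{-p}]=mK\qquad\text{a.e. in }\Omega .
\end{equation}
Classical solutions of Maz'ya's problem have this form \cite[Theorem~2.2]{LTZ}, and so do their bounded-mass limits \cite[Theorem~2.6]{LTZ}. A one-corner domain is a bounded planar Lipschitz domain that is \(C^2\) except for a corner at \(O\), as in \cite[Section~5]{LTZ}.

\begin{corollary}\label{cor:one-pole}
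\begin{enumerate}
\item Let \(\Omega\) be a one-corner domain and \(0<p<1\). Every solution of \eqref{eq:one-pole} belongs to \(C^{1,\gamma-1}_{\rm loc}(\Omega)\). For all large \(m\) there is exactly one solution, and it is classical.
\item Let \(\Omega\subset\R^n\) be a smooth bounded domain, \(n\ge3\), and \(p_n<p<1\). For all large \(m\), \eqref{eq:one-pole} has uncountably many solutions that are discontinuous almost everywhere.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) A solution of \eqref{eq:one-pole} is a weak solution of \eqref{eq:problem}. Since \(p_2=1\), Theorem~\ref{thm:regularity} gives its regularity and the interior bound \(\int_{B_r}u^{-p}\le Cr^\gamma\), with \(C\) independent of \(u\) and \(m\). By \cite[Lemma~2.7]{LTZ}, this bound implies \(G_\Omega[u^{-p}]\le CG_\Omega[d^{\gamma-2}]\). By \cite[Lemma~5.1]{LTZ} and its proof, \(G_\Omega[d^{\gamma-2}]\le CK\) and \(G_\Omega[K^{-p}]\le CK\).

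Hence every solution satisfies \(mK/2\le u\le mK\) for large \(m\), and is classical. On this order interval the map \(u\mapsto mK-\lambda G_\Omega[u^{-p}]\) has Lipschitz constant \(O(m^{-1-p})\) in the norm \(\sup|u|/K\). For large \(m\) it maps the interval into itself and has exactly one fixed point.

(2) On a smooth domain \(K\gtrsim d\), and \(G_\Omega[d^{-p}]\lesssim d\) because \(p<1\). Put \(F=2\lambda K^{-p}\) and \(v=mK-G_\Omega[F]\). For large \(m\) we have \(v\ge K\), so \(v\) is smooth and \(\Delta v=F>\lambda v^{-p}\) in \(\Omega\). Apply Theorem~\ref{thm:wild} in each open Whitney cube \(Q\) of \(\Omega\), and let \(u\) be the function assembled from these solutions. By \eqref{eq:extension},
\[
 (u-v)\one_Q=G_\Omega[F\one_Q]-\lambda G_\Omega[u^{-p}\one_Q].
\]
Summing over \(Q\) by monotone convergence gives \eqref{eq:one-pole}. There are uncountably many choices in each cube.
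\end{proof}

\begin{remark}
Two questions are not settled here. The first is the endpoint \(p=p_n\) for \(n\ge3\). By the proof of Theorem~\ref{thm:wild}, irregular solutions would exist there if \(\liminf_{\eps\downarrow0}\cA(\eps)>0\). The second is whether, for \(n\ge3\) and \(p_n<p<1\), a weak solution that is assumed continuous must be \(C^{1,\gamma-1}\).
\end{remark}

\section*{Declaration on the use of artificial intelligence}
This manuscript, including its proofs, was produced by an artificial intelligence system.

\end{document}
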